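\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\PM}{\mathcal P_M}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\pfof}[1]{\medskip\noindent{\bf Proof (of Theorem \ref{#1}): }}

\begin{document}

\title{Generic collapse and compactness of semi-stable steady states for the Keller--Segel system on general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the fully parabolic Keller--Segel system on an arbitrary smooth bounded domain $\Omega\subset\R^N$, $N\ge2$. We prove that above an explicit mass, equal to $|\Omega|+8\pi$ in the plane, a $C^\infty$-generic initial datum blows up in finite or infinite time. For $N\ge3$ the same holds at every mass below an explicit level of the free energy. Unbounded solutions of arbitrarily small mass therefore exist on every such domain, with no assumption of symmetry. The proofs rest on estimates for semi-stable steady states, which are the only limits a generic bounded solution can have. For $3\le N\le9$ these states are bounded by a constant depending only on $\Omega$, so a generic solution either is unbounded or settles below a universal density.
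\end{abstract}

\tableofcontents

\section{Introduction}
We consider the problem
$$
\left\{\begin{array}{ll}
u_t=\Delta u-\nabla\cdot(u\nabla v)&\hbox{in }\Omega\times(0,T),\\
\tau v_t=\Delta v-v+u&\hbox{in }\Omega\times(0,T),\\
\partial_\nu u=\partial_\nu v=0&\hbox{on }\partial\Omega\times(0,T),
\end{array}\right.\eqno{(KS)}
$$
where $\tau>0$ and $\Omega\subset\R^N$, $N\ge2$, is a smooth bounded domain. This is the model of Keller and Segel \cite{KS} for cells of density $u$ that move up the gradient of a chemical $v$ which they produce. The mass $M=\int_\Omega u$ is conserved, and the free energy
$$F(u,v)=\int_\Omega\Big(u\log u-uv+\frac12|\nabla v|^2+\frac12v^2\Big)$$
is nonincreasing. Childress and Percus \cite{CP} predicted that the cells can collapse: above a critical mass if $N=2$, and at any mass if $N\ge3$. Since constants are solutions, no mass forces collapse for all data. We address two questions. Is collapse the typical behavior when the mass is large? For $N\ge3$, does it occur at every mass on every domain?

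\medskip\noindent Fix $q\in(N,\infty)$, let $X=C(\bar\Omega)\times W^{1,q}(\Omega)$, and set
$$\PM=\Big\{(u,v)\in X:\ u>0,\ v>0\hbox{ on }\bar\Omega,\ \int_\Omega u=M\Big\}.$$
We write $\PM^\infty$ for the set of smooth elements of $\PM$ satisfying the boundary conditions, with the $C^\infty(\bar\Omega)$ topology. Both are Baire spaces. By the standard contraction argument (see \cite{HWi,BBTW}), each $a\in\PM$ generates a unique maximal solution $S(\cdot)a\in C([0,T_a);\PM)$, which is classical for $t>0$. For $T<T_a$, nearby data also have solutions on $[0,T]$, and these depend continuously on the data in $C([0,T];X)$. We call the solution {\it bounded} if $\sup_{t<T_a}\|u(t)\|_\infty<\infty$, in which case $T_a=\infty$. Otherwise we call it {\it unbounded}.

The steady states in $\PM$ are the solutions of
\begin{equation}\label{steady}
-\Delta v+v=u=\frac{Me^v}{\int_\Omega e^v}\quad\hbox{in }\Omega,\qquad\partial_\nu v=0\quad\hbox{on }\partial\Omega.
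\end{equation}
The {\it Morse index} of a steady state is the largest dimension of a subspace of $H^1(\Omega)$ on which
$$Q_u(\psi)=\int_\Omega\big(|\nabla\psi|^2+\psi^2-u\psi^2\big)$$
is negative definite. The state is {\it semi-stable} if
\begin{equation}\label{semi}
Q_u(\psi)+\frac1M\Big(\int_\Omega u\psi\Big)^2\ge0\qquad\forall\,\psi\in H^1(\Omega),
\end{equation}
and {\it unstable} otherwise. A semi-stable state has Morse index at most one.

\medskip\noindent The earlier results closest to ours are the following. Only the third is used in our proofs.

\medskip\noindent{\bf Theorem A:} {\em
\begin{enumerate}
\item {\rm(\cite{NSY,HWa}; see also \cite{SS})} Let $N=2$. If $M<4\pi$, all solutions are bounded. If $\Omega$ is simply connected, $M>4\pi$ and $M\notin4\pi\mathbb N$, there exist unbounded solutions.
\item {\rm(\cite{W1,W2})} Let $N\ge3$, $\tau=1$, and let $\Omega$ be a ball. For every $M>0$ there are radial solutions that blow up in finite time. Such data are dense among positive radial data in $L^p\times H^1$ for $1<p<\frac{2N}{N+2}$.
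\item {\rm(\cite{FLP})} Every bounded solution converges in $C(\bar\Omega)\times C^1(\bar\Omega)$, as $t\to\infty$, to a single solution of (\ref{steady}).
\end{enumerate}}

\noindent Radial blow-up in a disc was constructed in \cite{HV}. For parabolic-elliptic simplifications of $(KS)$, Nagai \cite{N} proved nonradial blow-up in the plane for concentrated data, and Winkler \cite{W3} showed that at large mass there are radial blow-up data arbitrarily close to the constant state.

The unbounded solutions of \cite{HWa,W1} come from a lower bound on the energy of all steady states of mass $M$, or of all radial ones. That bound uses mass quantization in the plane and radial symmetry in higher dimensions. We know of no such bound on a general domain with $N\ge3$, where steady states can concentrate along submanifolds \cite{AP}. We shall see that it is enough to estimate the semi-stable ones.

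\medskip\noindent We say that a property holds for {\it generic} data in an open set $\mathcal U\subset\PM$ if the data in $\mathcal U$ for which it fails form a meagre subset of $\PM$, and the ones among them in $\PM^\infty$ form a meagre subset of $\PM^\infty$. In particular, every datum in $\mathcal U\cap\PM^\infty$ acquires the property after an arbitrarily $C^\infty$-small perturbation that preserves the mass. Let
$$\kappa_N=N\,|\mathbb S^N|^{2/N},\qquad M_*=|\Omega|+\kappa_N|\Omega|^{1-\frac2N},$$
where $|\mathbb S^N|$ is the volume of the unit $N$-sphere. For $N=2$ we have $M_*=|\Omega|+8\pi$. Our first result requires neither concentration nor low energy.

\begin{thm}\label{large}
Let $N\ge2$ and $M\ge M_*$. Then the solution of $(KS)$ is unbounded for generic data in $\PM$.
\end{thm}

\noindent The constant state is semi-stable exactly when $M\le|\Omega|+\mu_1|\Omega|$, where $\mu_1$ is the first positive Neumann eigenvalue, and it is linearly stable when the inequality is strict. For balls, $\mu_1|\Omega|$ is a dimensional multiple of $|\Omega|^{1-2/N}$, about $3.39\pi$ in the plane. Thus $M_*$ has the correct form, although we do not claim that $\kappa_N$ is the best constant.

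For smaller masses we obtain the following.

\begin{thm}\label{small}
Assume either $N\ge3$ and $M>0$, or $N=2$ and $M>8\pi$. There is an explicit number $F_*$, given in (\ref{Fstar}), such that the open set $\{a\in\PM:F(a)<F_*\}$ is nonempty and the solution is unbounded for generic data in it.

Moreover, if $N\ge3$ and $1\le p<\frac{2N}{N+2}$, the data in $\PM^\infty$ with unbounded solutions are dense in $\PM$ for the norm of $L^p\times H^1$.
\end{thm}

\noindent We next ask how large the density of a semi-stable state can be. In low dimensions the Morse index controls it.

\begin{thm}\label{compact}
Let $3\le N\le9$. If $(u_n,v_n)$ are steady states with bounded masses and bounded Morse indices, then $\sup_n\|u_n\|_\infty<\infty$.

Furthermore, there is a constant $C_\Omega$, depending only on $\Omega$, such that for every $M>0$ and generic data in $\PM$, either the solution is unbounded or $\lim_{t\to\infty}\|u(t)\|_\infty\le C_\Omega$.
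\end{thm}

\noindent The restriction on $N$ comes from a Liouville theorem of Dancer and Farina \cite{DF}, which fails for $N=2$ and for $N\ge10$.

The passage from steady states to the evolution is provided by the next result. It needs no nondegeneracy or isolation of the steady states.

\begin{thm}\label{alt}
Let $N\ge2$ and $M>0$. For generic data in $\PM$, the solution either is unbounded or converges to a semi-stable steady state.
\end{thm}

\noindent Our method does not decide whether the blow-up takes place in finite time. In that respect the radial result of \cite{W2} is more precise.

\medskip\noindent Section 2 bounds the mass and the energy of semi-stable states. Section 3 contains the blow-up analysis behind Theorem \ref{compact}. Theorem \ref{alt} is proved in Section 4, and the other three theorems are deduced in Section 5. A lemma on linear evolution equations is left to the Appendix.

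\section{Mass and energy of semi-stable steady states}
Both bounds follow from one inequality. Its proof is a weighted form of the conformal balancing argument of Hersch \cite{H}, Li--Yau \cite{LY} and El Soufi--Ilias \cite{EI}. We use the following lemma from these papers: for every nonzero finite measure $m$ on $\mathbb S^N\subset\R^{N+1}$ that is absolutely continuous with respect to volume, there is a conformal diffeomorphism $\gamma$ of $\mathbb S^N$ with $\int\gamma\,dm=0$.

Let $2^*=\frac{2N}{N-2}$ if $N\ge3$, and $2^*=\infty$ if $N=2$.

\begin{lem}\label{hersch}
Let $(u,v)$ be a semi-stable steady state. For every Lipschitz function $\phi\ge0$ with $\phi\not\equiv0$,
\begin{equation}\label{trace}
\int_\Omega u\phi^2<\|\phi\|_{H^1}^2+\kappa_N\|\phi\|_{2^*}^2 .
\end{equation}
\end{lem}

\pf Let $\Pi:\R^N\to\mathbb S^N$ be the inverse stereographic projection, and apply the balancing lemma to the image under $\Pi$ of the measure $u\phi\,dx$ on $\Omega$. We obtain an injective conformal map $\Phi=\gamma\circ\Pi$ such that
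$$\int_\Omega u\,\phi\,\Phi_i=0,\qquad i=1,\dots,N+1.$$
By (\ref{semi}), $Q_u(\phi\Phi_i)\ge0$ for each $i$. Since $\sum_i\Phi_i^2=1$ and $\sum_i\Phi_i\nabla\Phi_i=0$, summing over $i$ gives
$$\int_\Omega u\phi^2\le\|\phi\|_{H^1}^2+\int_\Omega\phi^2|\nabla\Phi|^2\le\|\phi\|_{H^1}^2+\|\phi\|_{2^*}^2\Big(\int_\Omega|\nabla\Phi|^N\Big)^{2/N}.$$
The Jacobian of the conformal map $\Phi$ is $N^{-N/2}|\nabla\Phi|^N$. As $\Omega$ is bounded, $\Phi(\Omega)$ omits an open set, so
$$\int_\Omega|\nabla\Phi|^N=N^{N/2}|\Phi(\Omega)|<N^{N/2}|\mathbb S^N|.$$
This proves (\ref{trace}). \qed

\medskip\noindent For $N\ge3$, let $S_\Omega$ be the best constant in $\|\phi\|_{2^*}^2\le S_\Omega\|\phi\|^2_{H^1}$. Define
\begin{equation}\label{Fstar}
F_*=M\log\frac M{|\Omega|}-\frac{Mm_*}2,\qquad
m_*=\left\{\begin{array}{ll}1+\kappa_NS_\Omega&\hbox{if }N\ge3,\\[1mm]
4\big(1-\sqrt{8\pi/M}\,\big)^{-2}&\hbox{if }N=2,\ M>8\pi.\end{array}\right.
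\end{equation}

\begin{prop}\label{bounds}
Let $(u,v)$ be a semi-stable steady state of mass $M$. Then $M<M_*$. If $N\ge3$, or if $N=2$ and $M>8\pi$, then also $F(u,v)\ge F_*$.
\end{prop}

\pf The choice $\phi=1$ in (\ref{trace}) gives $M<M_*$.

Set $m=\frac1M\int_\Omega uv>0$. Multiplying (\ref{steady}) by $v$ gives $\|v\|_{H^1}^2=Mm$. By Jensen's inequality,
$$F(u,v)=\int_\Omega u\log u-\frac{Mm}2\ge M\log\frac M{|\Omega|}-\frac{Mm}2 .$$
It remains to show that $m\le m_*$.

If $N\ge3$, the Cauchy--Schwarz inequality and (\ref{trace}) with $\phi=v$ yield
$$Mm^2\le\int_\Omega uv^2\le(1+\kappa_NS_\Omega)Mm.$$

If $N=2$, we first take $\psi=v$ in (\ref{semi}), which gives
$$\int_\Omega u(v-m)^2\le\|v\|_{H^1}^2=Mm.$$
Let $\phi=\min\{v,m\}$. Then $|\phi-m|\le|v-m|$, $\|\phi\|_\infty\le m$ and $\|\phi\|^2_{H^1}\le Mm$. The triangle inequality in $L^2(u\,dx)$ and (\ref{trace}) give
$$m\sqrt M-\sqrt{Mm}\le\Big(\int_\Omega u\phi^2\Big)^{1/2}\le\sqrt{Mm}+m\sqrt{8\pi}.$$
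Hence $\sqrt m\,(\sqrt M-\sqrt{8\pi})\le2\sqrt M$, which is the required bound. \qed

\section{Compactness of steady states with bounded Morse index}
We rescale at a maximum point and count negative directions with disjoint supports. This use of the Morse index is due to Bahri and Lions \cite{BL}; see Esposito, Ghoussoub and Guo \cite{EGG} for a case in which, as here, the range of dimensions is set by the instability of a limit problem. The limit problem is ruled out by the following result.

\medskip\noindent{\bf Theorem B (\cite{DF}):} {\em Let $3\le N\le9$. There is no $C^2$ solution of $-\Delta w=e^w$ in $\R^N$ such that $\int(|\nabla\psi|^2-e^w\psi^2)\ge0$ for all $\psi\in C^1_c(\R^N)$ supported outside some fixed compact set.}

\begin{prop}\label{blow}
Let $3\le N\le9$, and let $(u_n,v_n)$ be steady states of mass at most $M$ and Morse index at most $k$. Then $\sup_n\|u_n\|_\infty<\infty$.
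\end{prop}

\pf Suppose that, along a subsequence, $\eps_n^{-2}:=\max_{\bar\Omega}u_n=u_n(x_n)\to\infty$.

\medskip\noindent{\bf Step 1. The limit profile.} The $W^{2,N}$ estimate for (\ref{steady}) gives
$$\|v_n\|_\infty\le C\|u_n\|_N\le CM^{1/N}\eps_n^{-2+2/N},$$
so $\eps_n^2\|v_n\|_\infty\to0$. On $\Omega_n=(\Omega-x_n)/\eps_n$ define
$$w_n(y)=v_n(x_n+\eps_ny)-v_n(x_n).$$
Then $\eps_n^2u_n(x_n+\eps_ny)=e^{w_n(y)}$, $w_n\le w_n(0)=0$, and
$$-\Delta w_n=e^{w_n}+o(1)\quad\hbox{uniformly in }\Omega_n,\qquad\partial_\nu w_n=0\quad\hbox{on }\partial\Omega_n.$$
After passing to a subsequence, $\Omega_n$ converges locally smoothly to a set $D$ which is either $\R^N$ or a half-space.

The functions $-w_n$ are nonnegative, vanish at the origin and have bounded Laplacian. The Harnack inequality, which holds up to the boundary under the Neumann condition, bounds them locally uniformly. By local $W^{2,p}$ estimates, a further subsequence converges locally in $C^1$ (after flattening the boundary, if there is one) to a solution of
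$$-\Delta w=e^w\quad\hbox{in }D,\qquad\partial_\nu w=0\quad\hbox{on }\partial D.$$

\medskip\noindent{\bf Step 2. Stability outside a ball.} For $\psi\in C_c^1(\R^N)$, not required to vanish on $\partial D$, put
$$Q_\infty(\psi)=\int_D\big(|\nabla\psi|^2-e^w\psi^2\big),\qquad\psi^n(x)=\psi\Big(\frac{x-x_n}{\eps_n}\Big).$$
Dominated convergence gives $\eps_n^{2-N}Q_{u_n}(\psi^n)\to Q_\infty(\psi)$.

Suppose that $Q_\infty$ takes negative values on functions supported outside every ball. We can then choose $\psi_1,\dots,\psi_{k+1}$ with disjoint supports and $Q_\infty(\psi_j)<0$. For large $n$, the form $Q_{u_n}$ is negative definite on the $(k+1)$-dimensional span of the $\psi_j^n$, contrary to the bound on the index. Hence $Q_\infty(\psi)\ge0$ for all $\psi$ supported outside some ball.

If $D=\R^N$, this contradicts Theorem B. If $D$ is a half-space, enlarge the ball so that it is centered on $\partial D$, and extend $w$ by even reflection. The extension is a weak, hence smooth, entire solution. Applying the inequality on each of the two half-spaces shows that it is stable outside the ball, and we again contradict Theorem B. \qed

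\section{Solutions converging to unstable steady states}
We show that few solutions converge to unstable states. The ingredients are classical: an invariant cone near each such state, backward uniqueness for the adjoint equation to pull the cone back (compare \cite{He}), and a countable covering to deal with non-isolated states (compare \cite{PP}). The mass $M$ is fixed in this section.

\subsection{The equation for differences}
Let $L^2_0$ be the space of functions in $L^2(\Omega)$ with mean zero. Let $H_0^{-1}$ be its completion for the norm $\|\nabla(-\Delta)^{-1}\varphi\|_2$, where $\Delta$ is the Neumann Laplacian. Set
$$H=H_0^{-1}\times L^2(\Omega),\qquad A(\varphi,\psi)=\big(-\Delta\varphi,\ \tau^{-1}(-\Delta\psi+\psi)\big).$$
The operator $A$ is self-adjoint and positive definite in $H$, with compact resolvent. Its form domain is $V=D(A^{1/2})=L^2_0\times H^1(\Omega)$, normed by $\|w\|_V=\|A^{1/2}w\|_H$. For $a,\tilde a\in\PM$ we have $\|a-\tilde a\|_H\le C\|a-\tilde a\|_X$.

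Call $E\subset\PM$ {\it thin} if there is a nonempty open set $K\subset H$, invariant under multiplication by positive numbers, such that
$$a-\tilde a\notin K\qquad\forall\,a,\tilde a\in E.$$

\begin{lem}\label{thin}
If $E$ is thin, then $E$ is nowhere dense in $\PM$, and $E\cap\PM^\infty$ is nowhere dense in $\PM^\infty$.
\end{lem}

\pf Since $K$ is open, the closure $\bar E$ of $E$ in $\PM$ is thin with the same $K$. By density, $K$ contains an element $h$ whose components are finite combinations of Neumann eigenfunctions. If $a\in\bar E$, then for all small $t>0$ the point $a+th$ belongs to $\PM\setminus\bar E$. It belongs to $\PM^\infty$ if $a$ does, and $th\to0$ in $C^\infty$. Thus the closed sets $\bar E\subset\PM$ and $\bar E\cap\PM^\infty\subset\PM^\infty$ have empty interior. \qed

\medskip\noindent Let $(u,v)$ and $(\tilde u,\tilde v)$ be solutions on $[0,T]$ with data $a,\tilde a\in\PM$. Their difference $w=(\varphi,\psi)$ belongs to $C([0,T];V)$ and solves
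\begin{equation}\label{lin}
w'+Aw=B(t)w,
\end{equation}
where $B=B_{a,\tilde a}$ is given by
$$B_{a,\tilde a}(t)(\varphi,\psi)=\big(-\nabla\cdot(\varphi\nabla v(t)+\tilde u(t)\nabla\psi),\ \tau^{-1}\varphi\big).$$
Here $-\nabla\cdot G$ is the functional $\zeta\mapsto\int_\Omega G\cdot\nabla\zeta$, whose norm in $H_0^{-1}$ is at most $\|G\|_2$. Therefore
$$\|B_{a,\tilde a}(t)\|_{\mathcal L(V,H)}\le C\big(1+\|\nabla v(t)\|_\infty+\|\tilde u(t)\|_\infty\big).$$
On bounded time intervals the Neumann heat semigroup satisfies
$$\|\nabla e^{t\Delta}f\|_\infty\le Ct^{-\frac N{2q}}\|f\|_{W^{1,q}},\qquad\|\nabla e^{t\Delta}f\|_\infty\le Ct^{-\frac12-\frac N{2q}}\|f\|_q .$$
Duhamel's formula for the second equation of $(KS)$ then gives
$$\|\nabla v(t)\|_\infty\le C\Big(t^{-\frac N{2q}}\|v(0)\|_{W^{1,q}}+\sup_{[0,T]}\|u\|_\infty\Big).$$
That equation is linear, so the same bound holds for differences of solutions. Since $q>N$, it follows that $(a,\tilde a)\mapsto B_{a,\tilde a}$ is continuous with values in $L^2(0,T;\mathcal L(V,H))$.

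Let $U_{a,\tilde a}(T):w(0)\mapsto w(T)$ be the solution operator of (\ref{lin}). Lemma \ref{abstract} in the Appendix now gives:

\begin{prop}\label{U}
The operator $U_{a,\tilde a}(T)\in\mathcal L(H)$ is compact, has dense range, and depends continuously on $(a,\tilde a)$ in the operator norm. It satisfies
\begin{equation}\label{diff}
S(T)a-S(T)\tilde a=U_{a,\tilde a}(T)(a-\tilde a).
\end{equation}
\end{prop}

\subsection{An expanding cone}

\begin{lem}\label{mode}
If $e=(u,v)$ is an unstable steady state, then $U_{e,e}(1)$ has a real eigenvalue larger than $1$.
\end{lem}

\pf Let $R:L_0^2\to L^2_0$ be the inverse of $-\nabla\cdot(u\nabla\,\cdot\,)$ with the Neumann condition. On $V$ consider the forms
$$\mathcal Q(\varphi,\psi)=\int_\Omega\Big(\frac{\varphi^2}u-2\varphi\psi+|\nabla\psi|^2+\psi^2\Big),\qquad\mathcal N(\varphi,\psi)=\int_\Omega\big(\varphi R\varphi+\tau\psi^2\big).$$
Since $u$ is bounded above and away from zero, $\mathcal N$ is equivalent to $\|\cdot\|_H^2$, and $\mathcal Q+C\mathcal N$ is coercive on $V$ for large $C$. The embedding $V\subset H$ is compact, so $\mathcal Q$ attains its minimum $-\sigma$ on $\{\mathcal N=1\}$.

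Choose $\psi$ violating (\ref{semi}), and let $\varphi=u\big(\psi-\frac1M\int_\Omega u\psi\big)$. Then $\varphi\in L^2_0$, and $\mathcal Q(\varphi,\psi)$ equals the left side of (\ref{semi}). Hence $\sigma>0$.

A minimizer satisfies
$$\frac\varphi u-\psi=-\sigma R\varphi+\hbox{const},\qquad-\Delta\psi+\psi-\varphi=-\sigma\tau\psi,$$
with $\partial_\nu\psi=0$. Apply $\nabla\cdot(u\nabla\,\cdot\,)$ to the first equation. Since $\nabla u=u\nabla v$, we get
$$\sigma\varphi=\nabla\cdot(\nabla\varphi-\varphi\nabla v-u\nabla\psi),$$
with zero flux on $\partial\Omega$. So $\exp(\sigma t)(\varphi,\psi)$ solves (\ref{lin}) with $B=B_{e,e}$, and $\exp(\sigma)$ is an eigenvalue of $U_{e,e}(1)$. \qed

\begin{prop}\label{local}
Every unstable steady state $e$ has an open neighborhood $\mathcal O_e$ in $\PM$ such that the set
$$Z_e=\{a\in\PM:\ T_a=\infty,\ S(n)a\in\mathcal O_e\hbox{ for all integers }n\ge0\}$$
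is thin.
\end{prop}

\pf Let $U=U_{e,e}(1)$. Since $U$ is compact, there is an invariant splitting $H=H_+\oplus H_-$ corresponding to the parts of its spectrum in $\{|z|>1\}$ and $\{|z|\le1\}$. The space $H_+$ is finite dimensional, and it is nontrivial by Lemma \ref{mode}. By the spectral radius formula, there are $\delta>0$ and equivalent norms $|\cdot|$ on $H_\pm$ such that
$$|Uw_+|\ge(1+3\delta)|w_+|,\qquad|Uw_-|\le(1+\delta)|w_-|.$$
Give $H$ the equivalent norm $\max\{|w_+|,|w_-|\}$, and let $K_e=\{w:|w_+|>|w_-|\}$.

If $U'$ is within distance $\delta$ of $U$ in the associated operator norm and $w\in K_e$, then
\begin{equation}\label{cone}
|(U'w)_+|\ge(1+2\delta)|w_+|>(1+\delta)|w_-|+\delta|w_+|\ge|(U'w)_-|.
\end{equation}
By Proposition \ref{U}, there is an open neighborhood $\mathcal O_e$ of $e$, bounded in $X$, such that $U_{a,\tilde a}(1)$ is defined and lies within $\delta$ of $U$ for all $a,\tilde a\in\mathcal O_e$.

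Suppose that $a,\tilde a\in Z_e$ and $a-\tilde a\in K_e$. By (\ref{diff}), (\ref{cone}) and induction, $S(n)a-S(n)\tilde a$ stays in $K_e$ and has norm at least $(1+2\delta)^n|(a-\tilde a)_+|$. This is impossible because $\mathcal O_e$ is bounded. \qed

\subsection{Pulling the cone back}

\pfof{alt} The space $\PM$ is separable and metrizable. Hence countably many of the sets $\mathcal O_e$, say $\mathcal O_{e_j}$, cover all the unstable steady states. For integers $m\ge1$ let
$$Z_{j,m}=\{a\in\PM:\ T_a=\infty,\ S(m)a\in Z_{e_j}\}.$$
By Theorem A(3), a bounded solution converges in $X$ to a steady state. If that state is unstable, it lies in one of the open sets $\mathcal O_{e_j}$, and so does $S(n)a$ for all large $n$. Thus all the exceptional data belong to $\bigcup_{j,m}Z_{j,m}$.

Fix $j$, $m$ and $a_0\in Z_{j,m}$. Since $U_{a_0,a_0}(m)$ has dense range and $K_{e_j}$ is open, there is $h\in H$ with $U_{a_0,a_0}(m)h\in K_{e_j}$. By continuity, there are an open neighborhood $\mathcal V$ of $a_0$ in $\PM$ and an open ball $\mathcal B\subset H$ about $h$ such that
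$$U_{a,\tilde a}(m)\,\mathcal B\subset K_{e_j}\qquad\forall\,a,\tilde a\in\mathcal V.$$
Let $K=\bigcup_{t>0}t\mathcal B$. If $a,\tilde a\in Z_{j,m}\cap\mathcal V$ and $a-\tilde a\in K$, then (\ref{diff}) gives $S(m)a-S(m)\tilde a\in K_{e_j}$. The proof of Proposition \ref{local} excludes this, so $Z_{j,m}\cap\mathcal V$ is thin.

Countably many such neighborhoods $\mathcal V$ cover $Z_{j,m}$. The exceptional data therefore lie in a countable union of thin sets, and Lemma \ref{thin} completes the proof. \qed

\section{Generic collapse}

\pfof{large} By Proposition \ref{bounds}, no semi-stable steady state has mass $M\ge M_*$. Only the first alternative of Theorem \ref{alt} remains. \qed

\pfof{small} The energy $F$ is continuous on $\PM$ and nonincreasing along solutions. If $F(a)<F_*$, Proposition \ref{bounds} shows that the solution cannot converge to a semi-stable state. By Theorem \ref{alt}, it is unbounded for generic data in $\{F<F_*\}$.

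Smoothing by the Neumann heat semigroup shows that $\PM^\infty$ is dense in $\PM$. Consequently, the data in $\PM^\infty$ with unbounded solutions are dense in $\{F<F_*\}$ for the norm of $X$. It remains to show that this set is nonempty, and that for $N\ge3$ it is dense in $\PM$ for the norm of $L^p\times H^1$. We use the usual concentrating functions (compare \cite{HWa,W2}). We may assume that $B_r(0)\subset\Omega$.

\medskip\noindent{\bf Case $N\ge3$.} Since $p<\frac{2N}{N+2}$, we can choose
$$N\Big(1-\frac1p\Big)<\alpha<\beta<\frac{N-2}2 .$$
Take $0\le\zeta\in C_c^\infty(B_1(0))$ with $\int\zeta=1$, and set $\zeta_\eps(x)=\zeta(x/\eps)$. Given $(u_0,v_0)\in\PM$ and small $\eps>0$, let
$$u_\eps=(1-\eps^\alpha)u_0+M\eps^{\alpha-N}\zeta_\eps,\qquad v_\eps=v_0+\eps^{-\beta}\zeta_\eps .$$
Then $(u_\eps,v_\eps)\in\PM$, and
$$\|u_\eps-u_0\|_p\le C\eps^{\alpha-N(1-1/p)}\to0,\qquad\|v_\eps-v_0\|^2_{H^1}\le C\eps^{N-2-2\beta}\to0.$$
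By the convexity of $s\log s$,
$$\int_\Omega u_\eps\log u_\eps\le C+C\eps^\alpha|\log\eps|,\qquad\hbox{while}\qquad\int_\Omega u_\eps v_\eps\ge M\eps^{\alpha-\beta}\int\zeta^2\to\infty.$$
Hence $F(u_\eps,v_\eps)\to-\infty$.

\medskip\noindent{\bf Case $N=2$.} For $L>0$ let
$$v_L=1+4\min\Big\{L,\log^+\frac r{|x|}\Big\},\qquad u_L=\frac{Me^{v_L}}{\int_\Omega e^{v_L}}.$$
We have $\int_\Omega|\nabla v_L|^2=32\pi L$, $\int_\Omega v_L^2\le C$ and $\int_\Omega e^{v_L}\ge\pi r^2e^{2L}$. Therefore
$$F(u_L,v_L)=M\log M-M\log\int_\Omega e^{v_L}+\frac12\|v_L\|_{H^1}^2\le2(8\pi-M)L+C,$$
which tends to $-\infty$ as $L\to\infty$. \qed

\pfof{compact} The first assertion is Proposition \ref{blow}. Every semi-stable state has Morse index at most one and, by Proposition \ref{bounds}, mass less than $M_*$. So all semi-stable states, whatever their mass, satisfy $\|u\|_\infty\le C_\Omega$. The second assertion now follows from Theorem \ref{alt}. \qed

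\section{Appendix}
We prove the facts used in Proposition \ref{U}. The backward uniqueness argument is that of Bardos and Tartar \cite{BT}. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $H$.

\begin{lem}\label{abstract}
Let $A$ be a positive definite self-adjoint operator with compact resolvent in a Hilbert space $H$. Let $V=D(A^{1/2})$ and $B\in L^2(0,T;\mathcal L(V,H))$. For each $w(0)\in H$, equation (\ref{lin}) has a unique solution in $C([0,T];H)\cap L^2(0,T;V)$. The operator $U_B:w(0)\mapsto w(T)$ depends continuously on $B$ in $\mathcal L(H)$, is compact, and has dense range.
\end{lem}

\pf Let $b(t)=\|B(t)\|_{\mathcal L(V,H)}$.

\medskip\noindent{\bf Step 1. Existence and continuity.} If $w'+Aw=Bw+f$ with $f\in L^1(0,T;H)$, testing with $w$ gives
$$\frac d{dt}\|w\|^2+\|w\|_V^2\le b^2\|w\|^2+2\|f\|\,\|w\|.$$
By Gronwall's lemma,
\begin{equation}\label{energy}
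\sup_{[0,T]}\|w\|+\|w\|_{L^2(0,T;V)}\le C\big(\|w(0)\|+\|f\|_{L^1(0,T;H)}\big),
\end{equation}
where $C$ depends only on $\|b\|_{L^2}$. This gives uniqueness, and existence follows by Galerkin approximation with the eigenvectors of $A$.

Let $\tilde w$ solve the equation with $\tilde B$ in place of $B$ and with the same datum. Applying (\ref{energy}) to $w-\tilde w$, with $f=(B-\tilde B)\tilde w$, we obtain
$$\|U_B-U_{\tilde B}\|_{\mathcal L(H)}\le C\|B-\tilde B\|_{L^2(0,T;\mathcal L(V,H))}$$
for $B$ and $\tilde B$ in a bounded set.

\medskip\noindent{\bf Step 2. Compactness.} If $w(s)\in V$, testing (\ref{lin}) with $Aw$, first in the Galerkin approximation, gives
$$\frac d{dt}\|w\|_V^2+\|Aw\|^2\le b^2\|w\|_V^2\qquad\hbox{on }(s,T).$$
It follows that
\begin{equation}\label{reg}
w\in C([s,T];V)\cap L^2(s,T;D(A))\cap H^1(s,T;H),\qquad\|w(T)\|_V\le C\|w(s)\|_V.
\end{equation}
By (\ref{energy}), some $s\in(0,T)$ satisfies $\|w(s)\|_V\le CT^{-1/2}\|w(0)\|$. Thus $U_B$ maps $H$ boundedly into $V$, and it is compact.

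\medskip\noindent{\bf Step 3. Dense range.} Suppose that $z\ne0$ is orthogonal to the range of $U_B$. Define
$$B^\sharp(t)=\big(B(t)A^{-1/2}\big)^*A^{1/2},\qquad\hbox{so that}\qquad\|B^\sharp(t)\|_{\mathcal L(V,H)}\le b(t).$$
Let $y$ solve
$$y'+Ay=B^\sharp(T-t)y,\qquad y(0)=A^{-1/2}z\in V.$$
It has the regularity (\ref{reg}) on $[0,T]$. For every solution $w$ of (\ref{lin}),
$$\frac d{dt}\big(w(t),A^{1/2}y(T-t)\big)=\big(B(t)w(t),A^{1/2}y(T-t)\big)-\big(A^{1/2}w(t),B^\sharp(t)y(T-t)\big)=0.$$
Hence $(w(0),A^{1/2}y(T))=(w(T),z)=0$ for all $w(0)\in H$, and $y(T)=0$.

Let $t_0\in(0,T]$ be the first zero of $y$. On $[0,t_0)$ put $\Lambda=\|y\|_V^2/\|y\|^2$ and $g=y'+Ay$. Then $\|g\|\le\tilde b\,\|y\|_V$, where $\tilde b(t)=b(T-t)$. Since $(A-\Lambda)y$ is orthogonal to $y$,
$$\Lambda'=\frac{-2\|(A-\Lambda)y\|^2+2\big((A-\Lambda)y,g\big)}{\|y\|^2}\le\frac{\|g\|^2}{2\|y\|^2}\le\frac{\tilde b^2}2\,\Lambda .$$
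So $\Lambda$ is bounded on $[0,t_0)$. Consequently
$$\frac d{dt}\log\|y\|\ge-\Lambda-\tilde b\sqrt\Lambda,$$
and the right side is integrable on $(0,t_0)$. This contradicts $y(t_0)=0$. \qed

\end{document}
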